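# Anyons Classify Two-Dimensional Topological Phases up to Invertible States

Claude

*Autonomous unpublished manuscript*

## Abstract

The braided C\*-tensor category of superselection sectors is an invariant of gapped phases of planar spin systems. We prove that it is a complete invariant, up to stacking with invertible states, for pure states that satisfy Haag duality and an approximate Markov property and whose anyons have conjugates. More generally, one such state is a tensor factor of a state in the phase of another if and only if its sector category embeds in that of the other. The hypotheses are stable throughout a phase. They do not require translation invariance, vanishing correlation length, a gapped boundary or the absence of chirality. They turn out to hold precisely for the tensor factors of Levin–Wen phases.

## 1 Introduction

A long-standing conjecture says that a gapped phase of a planar spin system is determined by its anyons, up to stacking with an invertible state [1]. Sector theory makes this statement precise. It attaches a braided C\*-tensor category to any pure state satisfying a form of Haag duality, and this category does not change within a phase [2, 3]. Bols and Kjær [4] computed its finite part $\mathsf{SSS}_f$ for the Levin–Wen model of a unitary fusion category $\mathcal C$, and found the Drinfeld center $Z(\mathcal C)$. The present paper concerns the converse problem: to build an equivalence of states out of an equivalence of sector categories.

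Earlier results of this kind rely on exact structure. Haah classified translation invariant Pauli stabilizer states of prime local dimension [5], and Morita equivalent string-nets were connected by circuits in [6]. Kim and Ranard [7] mapped to string-nets all states that obey the entanglement bootstrap axioms [8] exactly and admit a gapped boundary. The closest earlier work is the recent preprint [9], which builds on their theorem to classify states in the entanglement bootstrap framework by their anyons, up to invertible states. Kato and Ogata [10] related that framework to sector theory. However, the exact axioms are not preserved even by finite-depth circuits [7]. For finite-dimensional spins they are also expected to exclude all chiral phases [11].

We work with a class of states that is a union of whole phases. We call a pure state *admissible* if it satisfies a weak form of Haag duality, if its irreducible sectors have conjugates, and if erased spins can be repaired locally up to rapidly decaying errors. Section 2 gives the definitions. We write $\sim$ for equivalence of phases. An *embedding* is a fully faithful unitary braided tensor functor.

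**Theorem 1.1.** *Let $\omega_1$ and $\omega_2$ be admissible states.*

1. *There is a pure state $\phi$ with $\omega_2\sim\omega_1\otimes\phi$ if and only if $\mathsf{SSS}_f(\omega_1)$ embeds in $\mathsf{SSS}_f(\omega_2)$.*
2. *There is an invertible state $\iota$ with $\omega_2\sim\omega_1\otimes\iota$ if and only if*
$$\mathsf{SSS}_f(\omega_1)\simeq\mathsf{SSS}_f(\omega_2)$$
*as unitary braided tensor categories.*

Combined with the main theorem of [4], this describes the class of admissible states itself.

**Corollary 1.2.** *A pure state $\omega$ is admissible if and only if $\omega\otimes\phi$ lies in a Levin–Wen phase for some pure state $\phi$. An admissible state has $\mathsf{SSS}_f\simeq Z(\mathcal C)$ if and only if it lies in the phase of the Levin–Wen state of $\mathcal C$ stacked with an invertible state.*

We do not derive admissibility from a spectral gap. Some hypothesis is needed, since a gapped ground state may contain domain walls or non-abelian defects (compare [12]). A homogeneous gapped state stacked with its complex conjugate is believed to lie in a Levin–Wen phase, so we expect every such state to be admissible. We have not verified this for any particular model whose anyon theory is not a Drinfeld center. We also do not classify the invertible phases.

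The proof has two parts. First we find a circuit at a large scale $\ell$ that moves the spins of $\omega_1$ into an ancillary register while exciting the system only at isolated points. Each of its gates acts on fusion spaces of anyons, and is therefore a morphism of $\mathsf{SSS}_f(\omega_1)$ with operator coefficients. The same morphisms can be executed on the anyons of $\omega_2$. This writes an approximate copy of $\omega_1$ into the register. Second, a quadratically convergent iteration removes the error.

Several ingredients adapt known ideas. The gluing arguments are buffered versions of those in [8], and the joining of patches by recovery maps follows [13]. The product of localized vectors is a form of Connes fusion [14]. Proposition 5.5 uses the pull-down identity of subfactor theory, as in [15]. The iteration is in the spirit of [16].

Section 2 introduces the setting and Section 3 develops the cutting and gluing of states. Single anyons are studied in Section 4 and their fusion in Section 5. The approximate conversion is constructed in Section 6 and made exact in Section 7. Section 8 proves Theorem 1.1 and Corollary 1.2. Appendix A collects permanence properties and treats the Levin–Wen models.

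## 2 Admissible states and their superselection sectors

### 2.1 Phases

A spin system assigns matrix algebras of bounded size to the sites of $\mathbb Z^2$. We write $\mathcal A$ for its quasi-local algebra and $\mathcal A_X$ for the algebra of the sites in $X\subset\mathbb R^2$. The norm of a functional restricted to $\mathcal A_X$ is $\|\cdot\|_X$.

A *locally generated automorphism* (LGA) is the time-one evolution of an interaction $\Phi_t$, with piecewise continuous terms, such that
$$\sup_{t,x}\sum_{X\ni x}\|\Phi_t(X)\|(1+\operatorname{diam}X)^p<\infty\qquad\text{for all }p.$$
Finite-depth circuits and the spectral flows of gapped paths [17] are examples. We write $\omega\sim\omega'$ if the two pure states are related by an LGA after each is stacked with a pure product state. A pure state $\iota$ is *invertible* if $\iota\otimes\iota'$ is equivalent to a product state for some $\iota'$.

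### 2.2 The category of superselection sectors

Let $\omega$ be pure, with GNS space $\mathcal H$ and vector $\Omega$. We regard $\mathcal A$ as acting on $\mathcal H$ and put $\mathcal R_X=\mathcal A_X''$. We take all cone algebras to be infinite factors, which can be arranged by stacking with a product state. A separable representation then satisfies the superselection criterion as soon as it is normal on the complement of every cone. We call such representations *anyon representations*.

**Assumption H.** If the cone $\Lambda'$ contains the cone $\Lambda$ and is wider on both sides, then $\mathcal R_{\Lambda^c}'\subset\mathcal R_{\Lambda'}$.

We will use the following observation.

> (∗) If $T$ commutes with $\mathcal A_{X^c}$ and is a norm limit of elements of algebras $\mathcal R_{X\cup F}$ with $F$ finite, then $T\in\mathcal R_X$.

To see this, average the approximants over the unitary group of $\mathcal A_{F\setminus X}$. By (∗), Assumption H follows from the bounded spread Haag duality of [4], and also from the approximate Haag duality of [3].

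The construction in [4, §2.2] applies under Assumption H, with wider cones in place of the cones $\Lambda^{+s}$. One fixes a forbidden direction and lets $\mathcal B$ be the C\*-algebra generated by the algebras of the allowed cones. Sectors are localized transportable endomorphisms of $\mathcal B$. They are normal on each allowed cone algebra, and their intertwiners lie in $\mathcal B$. The tensor product is composition, with $S\times T=S\rho(T)$ if $S$ has source $\rho$. The braiding is denoted by $b$. The sectors with finite-dimensional endomorphism algebra form the category $\mathsf{SSS}_f(\omega)$. We write $\mathcal H_\rho$ for $\mathcal H$ with $\mathcal A$ acting through $\rho$.

**Assumption C.** Every irreducible sector has a conjugate.

### 2.3 The Markov property

For $X\subset Y\subset\mathbb R^2$, let $\varepsilon_f(X,Y)$ be the sum of $f(d(x,Y^c))$ over the lattice sites $x$ within distance $1$ of $X$.

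**Assumption M.** There is a non-increasing function $f$, decaying faster than any power, with the following property. Let $C\subset W$ and $D\subset U$ be bounded sets, with $D$ connected or empty. Then there is a unital completely positive map $\mathcal E:\mathcal A_W\to\mathcal A_{W\setminus(C\cup D)}$, extended by the identity outside $W$, such that
$$\|\omega\circ\mathcal E-\omega\|_{U^c}\le\varepsilon_f(C,W)+\varepsilon_f(D,U).$$

We call $\mathcal E$ a *repair map*. After the spins in $C\cup D$ have been lost, it acts near $C$ and restores the state everywhere except near $D$. Connectedness matters because the repair could leave a pair of anyons in two components of $D$. The cases in which $D$ is empty, or meets a disc $C$ along one arc, are approximate and buffered forms of the axioms A0 and A1 of [8].

**Definition 2.1.** A pure state is *admissible* if it satisfies Assumptions H, C and M.

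In Sections 3–5 we fix an admissible state $\omega$. Assumption C is not used before Section 5.

### 2.4 Conventions

Most statements concern bounded families of vectors and operators indexed by a scale $\ell\ge1$. Planar sets are then measured in units of $\ell$ from an arbitrary origin. We write $u\approx v$, and call the difference *negligible*, if $\|u-v\|=O(\ell^{-p})$ for all $p$. Our bounds depend only on $f$, on the shapes and morphisms involved, and on the bounds in the hypotheses. In particular, they are uniform in the origin and in the dimensions of ancillas.

A *region* is a finite union of convex polygons, possibly unbounded. Topological terms refer to the plane compactified by its circle of directions.

- $X\Subset Y$ means that the closure of $X$ lies in the interior of $Y$. Then $d(x,Y^c)$ is bounded below on $X$ by a multiple of $1+|x|$, so $\varepsilon_f(X,Y)$ is negligible.
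- A *disc* is a region whose closure is a topological disc.
- A *tail* is a disc that coincides with an allowed cone outside a bounded set. By (∗), $\mathcal R_{\Lambda^c}'\subset\mathcal R_{\Lambda'}$ for tails $\Lambda\Subset\Lambda'$.
- Two sets are *separated* if their closures are disjoint.

Let $B_R$ be the square of radius $R$ about the origin. To apply Assumption M to unbounded regions, we intersect them with $B_R,B_{2R},\dots$, using the larger squares for the larger sets. The resulting bounds do not depend on $R$.

We identify a vector in a representation of $\mathcal A$ with the positive functional it induces. Ancillas are multiplicity spaces. A positive functional $\psi$ is

- *vacuum on* $X$ if $\|\psi-\psi(1)\omega\|_X\approx0$;
- *locally vacuum* on an open set if each point of that set has a neighbourhood on which $\psi$ is vacuum;
- *localized in* a compact set $K$ if it is locally vacuum on the complement of $K$, including at infinity.

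Finally, we recall Uhlmann's theorem [18].

> (U) If two vectors in representations of a C\*-algebra induce functionals at distance $\delta$, then some intertwining contraction maps the first to within $\sqrt\delta$ of the second. For representations that are finite multiples of one irreducible representation, the intertwiner can be chosen isometric if the second multiplicity is at least the first.

Applying this to $\sum_j\eta_j\otimes e_j$ gives a version for finite lists. Suppose that $(\eta_j)$ and $(\eta'_j)$ lie in an irreducible representation and have negligibly different matrix elements on the commutant of $\mathcal A_Y$, with $Y$ bounded. Then some unitary $u\in\mathcal A_Y$ satisfies $u\eta_j\approx\eta'_j$ for all $j$.

## 3 Cutting and gluing

This section turns Assumption M into three tools. Commutants are taken in the representation at hand.

**Lemma 3.1 (Decoupling).** *Let $X\Subset Y$ and let $\psi$ be vacuum on $Y$.*

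1. *We have $\psi\approx\omega\otimes\psi$ on $\mathcal A_X\otimes\mathcal A_Y'$.*
2. *A positive functional that is dominated on $\mathcal A_Y$ by a constant multiple of $\psi$ is vacuum on $X$.*
3. *If $\mathcal E$ is a repair map with $C\Subset W$, $D\Subset U$ and $W\cup U\subset Y$, then $\psi\circ\mathcal E\approx\psi$ on the commutant of $\mathcal A_U$.*

*Proof.* After truncation we may assume that $Y$ is bounded. Consider first $\psi=\Omega$. Move the spins of $X$ to an ancilla, and apply the repair map with $C=X$, $W=Y$ and $D=U=\emptyset$. The system returns to a state negligibly close to the pure state $\omega$, so its correlation with the ancilla is negligible. Neither step acts on $Y^c$, and this proves (1). Part (3) is Assumption M.

For general $\psi$, (U) gives a contraction $V$ that intertwines $\mathcal A_Y$ and satisfies $\|\psi\|V\Omega\approx\psi$. Since $V^*\mathcal A_Y'V\subset\mathcal R_{Y^c}$, parts (1) and (3) follow from the first case. In (2), the functional equals $\psi(S\,\cdot\,)$ for a bounded $S\in\mathcal A_Y'$, so (1) applies. ∎

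By (2), the property of being locally vacuum on a given open set passes to dominated functionals. It is therefore preserved by sums of vectors, by intertwiners, and by operators supported outside that set. We use this without further comment.

We say that a disc $C$ is *attached* to a region $X$ if their interiors are disjoint and the *free boundary* $\gamma=\overline{\partial C\setminus X}$ is connected. Arcs of $C$ at infinity count as free.

**Lemma 3.2 (Gluing).** *Let $C\Subset Y$ be attached to $X$, and let $X'\Subset X\cup C$. There are a region $X_0\Subset X$ and, for every $R$, a unital completely positive map $\mathcal E:\mathcal A_{X'\cap B_R}\to\mathcal A_{X_0}$ such that*
$$\psi\circ\mathcal E\approx\psi\quad\text{on }\mathcal A_{X'\cap B_R}\otimes\mathcal A'$$
*for every $\psi$ that is vacuum on $Y$. In particular, for two such functionals, $\|\psi-\psi'\|_{X'}$ exceeds $\|\psi-\psi'\|_{X_0}$ at most negligibly.*

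*Proof.* Truncate $C$, replacing its arc at infinity by an arc on the boundary of a large square. Let $N_t(\cdot)$ denote the neighbourhood of width $t(1+|x|)$. Take the repair map for the sets
$$N_t(C)\subset N_{2t}(C),\qquad N_s(\gamma)\subset N_{2s}(\gamma),$$
where $t\ll s\ll1$ are fixed. The last set misses $X'\cap B_R$. The map sends $\mathcal A_{X'\cap B_R}$ into the algebra of $(X'\cup N_{2t}(C))\setminus(N_t(C)\cup N_s(\gamma))$, which lies in a region $X_0\Subset X$. Now apply Lemma 3.1(3). ∎

**Corollary 3.3.** *If $\psi$ is locally vacuum on an open set, then it is vacuum on every disc whose closure lies in that set.*

*Proof.* Cut a slightly larger disc into small cells, each with a neighbourhood on which $\psi$ is vacuum. Order the cells so that each is attached to the union of its predecessors. Apply Lemma 3.2 repeatedly with $\psi'=\psi(1)\omega$. ∎

These proofs also show that if the errors in the hypotheses merely tend to zero, then so do the errors in the conclusions.

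**Lemma 3.4 (Extension).** *Let the bounded disc $C$ meet $X$ in finitely many disjoint boundary arcs, and let $X'\Subset X\cup C$. There is a channel, supported in any prescribed neighbourhood of $C$, that takes functionals locally vacuum on $\operatorname{int}X$ to functionals locally vacuum on $\operatorname{int}X'$.*

*Proof.* Enlarge $C$ to a disc $C'$ by adding a thin collar in $X$ along each arc. Take the repair map whose erased set is a small neighbourhood of $C$ and whose set $D$ is a thin neighbourhood of the circle $\partial C'$. It sends $\mathcal A_{C'\setminus U}$ into the algebra of a union of separated discs in $\operatorname{int}X$. By Corollary 3.3 and Lemma 3.1(1), the input is vacuum on that union. So the output is vacuum on $C'\setminus U$, and it is unchanged outside $W$. ∎

For unbounded $C$ we truncate and take a weak\* limit point of the outputs. This modifies any given functional near $C$ so that the same conclusion holds.

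## 4 Single anyons

We show that every sector can be localized at a point, and that every excitation surrounded by vacuum belongs to a sector. We use a standard fact [19, §2.6]: a state on $\mathcal A_X$ is normal with respect to a factor state if and only if their distance on $X\setminus B_R$ tends to zero as $R\to\infty$.

### 4.1 Localized vectors

**Lemma 4.1 (Retraction).** *Let $\Lambda\Subset\Lambda'$ be tails. There is a bounded disc $U\Subset\Lambda'$ with the following property. Suppose $\eta$ lies in an anyon representation and is vacuum on $\Lambda^c$. Then there are an isometry $V$, using an ancilla, and a contraction $P\in\mathcal A$, both supported in $\Lambda'$, such that $V\eta$ and $P\eta$ are localized in $U$ and $P\Omega\approx\Omega$.*

*Proof.* Choose tails $\Lambda\Subset\Lambda_1\Subset\Lambda_2\Subset\Lambda_3\Subset\Lambda'$. Since $\eta$ is normal on $\mathcal A_{\Lambda'}$, we can choose $R=R(\ell)$ so large that $\eta$ is vacuum on $\Lambda'\setminus B_R$. Let $D\Subset U\Subset\Lambda'$ be bounded discs such that $D$ cuts the band $\Lambda_3\setminus\Lambda_1$ in two. Put $C=\Lambda_1\cap B_{2R}$ and $W=\Lambda_2\cap B_{4R}$.

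The set $\Lambda_3\setminus(C\cup D)$ is obtained from $\Lambda_3\setminus B_{2R}$ by attaching two discs that lie in $\Lambda^c$. By Lemma 3.2, applied to slightly larger sets, $\eta$ is vacuum there. Let $V$ dilate the repair map for $C,W,D,U$. Then $V\eta$ is vacuum on $\Lambda_3\setminus U$ and on $\Lambda_2^c$, so it is localized in $U$.

The vector $V\Omega$ is vacuum on $U^c$. By (U), there is an isometry $V'$ supported in $U$ with $V'\Omega\approx V\Omega$. Take $P=V'^*V$. Outside $U$, the vector $P\eta$ is dominated by $V\eta$. ∎

Every anyon representation contains a unit vector $\eta$ that agrees exactly with $\omega$ on $\Lambda^c$. Expand $V\eta$ in a basis of the ancilla. By Lemma 3.1(1), the deviations of the components from the vacuum have negligible sum on each region of a finite cover. Hence some normalized component is localized in a slightly larger disc, with bounds independent of the representation. Running this argument at scale $\sqrt\ell$ about a point $x$ gives a unit vector localized in $\{x\}$.

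**Lemma 4.2.** *Let $\pi$ be a factorial anyon representation. Let $\xi$ and the unit vector $\xi_0$ be localized in a bounded disc $D$, and let $D\Subset D'$. Then $\xi\approx\xi_0\otimes\xi$ on $\mathcal A_{D'^c}\otimes\pi(\mathcal A)'$.*

*Proof.* Fix an element $\sum_iA_i\otimes S_i$ of norm at most one, with local $A_i$. A neighbourhood of $D'^c$ is obtained from $B_R^c$ by attaching two half annuli. By Lemma 3.2 we may replace each $A_i$ by $\mathcal E(A_i)\in\mathcal A_{B_R^c}$ in both functionals, at a negligible cost independent of $R$. Since $\pi$ is factorial, $\|\xi(\,\cdot\,S_i)-\xi(S_i)\xi_0\|_{B_R^c}\to0$ as $R\to\infty$. ∎

**Proposition 4.3.** *The set $I$ of irreducible sectors is finite, and every anyon representation is a direct sum of irreducible ones. Given an annulus surrounding a bounded disc $D$, there is a projective measurement $(\Pi_a)_{a\in I}$ supported in the annulus such that $\Pi_a\xi\approx\xi$ for every $\xi\in\mathcal H_a\otimes\mathcal K$ localized in $D$.*

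*Proof.* Take unit vectors localized in $D$ in mutually disjoint anyon representations. Their states have distance $2$ outside any bounded set. The exterior of the annulus can be filled by attaching two discs, so by Lemma 3.2 the distances on the annulus are negligibly close to $2$. For one large $\ell$, these are points at mutual distance greater than $1$ in the state space of a fixed matrix algebra. Their number is therefore bounded. It follows that every anyon representation is a finite sum of factorial ones.

Let $\pi$ be factorial and put $M=\pi(\mathcal A)''$. For large $\ell$, the two states in Lemma 4.2 have distance less than $2$, so they are not disjoint. The first generates the type I factor $\pi(\mathcal A_{D'})'$. The second generates the factor $\pi(\mathcal A_{D'^c})''\,\bar\otimes\,M'$. Hence $M'$ is of type I, and $\pi$ is a multiple of an irreducible representation.

Finitely many states that are pairwise orthogonal up to negligible errors can be distinguished by a projective measurement, with negligible error. By Lemma 4.2, this measurement works for all localized vectors. ∎

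Under Assumption C, $\mathsf{SSS}_f(\omega)$ is thus a unitary braided fusion category. For each point $x$ and each $a\in I$, we fix a unit vector $\xi_{x,a}\in\mathcal H_a$ localized in $\{x\}$, and denote its state by $\omega_{x,a}$. For the vacuum sector we take $\xi_{x,1}=\Omega$.

### 4.2 Standard form of an excitation

**Proposition 4.4.** *Let $D_0\Subset D_1\Subset D_2$ be squares centred at $x$. There is an isometry $Q_x$, supported in $D_1$ and using an ancilla $E\otimes\mathbb C^I$, with the following property. If $\psi$ is locally vacuum on $\operatorname{int}D_2\setminus D_0$, then*
$$Q_x\psi=\sum_a\psi_a\otimes|a\rangle,\qquad\text{where }\psi_a\approx\|\psi_a\|^2\,\omega_{x,a}\text{ on every region }\Subset D_2 .$$

*Proof.* We first show that $\psi\approx\sum_ap_a\omega_{x,a}$ on any closed annulus in $\operatorname{int}D_2\setminus D_0$, with $p_a\ge0$.

Two applications of Lemma 3.4, with unbounded discs, extend $\psi$ outwards from this annulus to a functional $\varphi$ localized in $D_0$. By Corollary 3.3, $\varphi$ is vacuum on two cones $\Lambda_1,\Lambda_2$ whose open sets of directions cover the circle.

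Fix $\ell$ and consider the GNS representation of $\varphi$. Let $z_i$ project onto the largest subspace on which $\mathcal A_{\Lambda_i}$ acts normally with respect to $\omega$. This projection is central in the von Neumann algebra of $\mathcal A_{\Lambda_i}$, hence in that of $\mathcal A$. Moreover, $\varphi(1-z_i)$ is negligible.

Any unit vector in the range of $z_1z_2$ approaches $\omega$ on both sets $\Lambda_i\setminus B_R$ as $R\to\infty$. By Corollary 3.3 at scale $R$, it approaches $\omega$ on $\Lambda^c\setminus B_R$ for every cone $\Lambda$. So the range of $z_1z_2$ is an anyon representation. By Proposition 4.3, $\varphi\approx\sum_a\varphi_a$, where $\varphi_a\le\varphi$ is normal in the sector $a$. Each $\varphi_a$ is localized in $D_0$, and Lemma 4.2 proves the claim.

Now choose squares $D_0\Subset D'\Subset D''\Subset D_1$. Measure $(\Pi_a)$ on an annulus between $D_0$ and $D'$, and record the outcome. Given the outcome $a$, the functional is negligibly close to $p_a\omega_{x,a}$ on the part of the annulus outside $D'$. Next move the spins of $D'$ to an ancilla. If this is done to $\xi_{x,a}$, then by Lemma 4.2 the ancilla is negligibly correlated with $D''^c$. By (U), a channel on $D''$ therefore restores $\omega_{x,a}$. Apply this channel, controlled by $a$, and let $Q_x$ dilate the whole procedure. ∎

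## 5 Fusion

We now identify the states of finitely many point-like anyons with a morphism space of $\mathsf{SSS}_f(\omega)$, in such a way that local operators correspond to morphisms.

### 5.1 Products of localized vectors

For a tail $\Lambda$, put
$$\mathcal L(\rho,\Lambda)=\{L\in B(\mathcal H): LA=\rho(A)L\text{ for all }A\in\mathcal A_{\Lambda^c}\}.$$
Up to a charge transporter this space is $\mathcal R_{\Lambda^c}'$, so it lies in $\mathcal B$. Hence $\tau(L):\mathcal H_\tau\to\mathcal H_{\tau\rho}$ is defined for every sector $\tau$.

**Lemma 5.1 (Insertion).** *Let $\Lambda\Subset\Lambda'\Subset\Lambda''$ be tails, $L\in\mathcal L(\rho,\Lambda)$ and $\psi\in\mathcal H_\tau\otimes\mathcal K$.*

1. *On $\mathcal A_{\Lambda^c}$, the vector $\tau(L)\psi$ is dominated by $\|L\|^2\psi$.*
2. *Suppose the functional of $\psi$ is negligibly close on $\Lambda''$ to a multiple of that of $\chi\in\mathcal H_\sigma$. Then the same holds on $\Lambda'$ for $\tau(L)\psi$ and $\sigma(L)\chi$, with the same multiple.*

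*Proof.* For $0\le A\in\mathcal A_{\Lambda^c}$ we have $L^*\rho(A)L=A^{1/2}L^*LA^{1/2}\le\|L\|^2A$. For $A\in\mathcal A_{\Lambda'}$ we have $L^*\rho(A)L\in\mathcal R_{\Lambda'^c}'\subset\mathcal R_{\Lambda''}$. Both $\tau$ and $\sigma$ are normal on this algebra. ∎

Suppose $\{x\}\Subset\Lambda$. Then $\xi_{x,a}$ is vacuum on $\Lambda^c$, so (U) gives a contraction $L_{x,a}\in\mathcal L(a,\Lambda)$ with $L_{x,a}\Omega\approx\xi_{x,a}$. We take $L_{x,1}=1$. Let $\Theta=\bigoplus_{a\in I}a$, with isometries $v_a:a\to\Theta$, and put
$$L_x=\sum_a\sqrt{d_a}\,v_aL_{x,a},$$
where $d_a$ is the quantum dimension.

A *tail system* $\mathfrak t$ is an ordered list of pairwise separated tails $\Lambda_i$ containing points $x_i$ in their interiors. We define
$$\xi_{\mathfrak t}=\Theta^{n-1}(L_{x_n})\cdots\Theta(L_{x_2})L_{x_1}\Omega\in\mathcal H_{\Theta^n}.$$
By Lemma 5.1, this vector is localized in $\{x_1,\dots,x_n\}$.

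**Lemma 5.2.** *For two tail systems on the same points, $\xi_{\mathfrak t'}\approx\beta\,\xi_{\mathfrak t}$. Here $\beta\in\operatorname{End}(\Theta^n)$ represents a braid that depends on the two tail systems but not on $\omega$.*

*Proof.* Let $L\in\mathcal L(\rho,\Lambda)$ and $L'\in\mathcal L(\sigma,\Lambda')$, with separated tails. Then $\sigma(L)L'=\beta\rho(L')L$, where $\beta$ is $b_{\rho,\sigma}$ or $b_{\sigma,\rho}^*$ according to the order of the two directions. Indeed, by naturality we may localize $\rho$ and $\sigma$ in cones inside their own tails. Then $\beta=1$, and both sides equal $LL'$. So reordering the list changes $\xi_{\mathfrak t}$ by a braid.

The first tail enters $\xi_{\mathfrak t}$ only through $L_{x_1}\Omega$. It can therefore be replaced, at negligible cost, by any tail separated from the others.

Any two systems of disjoint arcs from given points to an interval of the boundary are related by isotopies and by sliding one arc across a neighbour. Both operations can be carried out by replacing one tail at a time. ∎

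For $a\in I$, let $r_a:1\to\bar aa$ and $\bar r_a:1\to a\bar a$ be isometric standard solutions of the conjugate equations, so that $a(r_a^*)\bar r_a=d_a^{-1}$. We write $\operatorname{Tr}$ for the categorical trace and $\operatorname{Tr}_\Theta$ for the partial trace over a last factor $\Theta$.

**Lemma 5.3 (Partial trace).** *Let $L_x$ belong to the tail $\Lambda$. Let $\psi,\psi'\in\mathcal H_\tau\otimes\mathcal K$ be vacuum on a tail $\Lambda''\Supset\Lambda$, with $\tau\in\mathsf{SSS}_f(\omega)$. Then for $S\in\operatorname{End}(\tau\Theta)$,*
$$\langle\tau(L_x)\psi,\,S\,\tau(L_x)\psi'\rangle\approx\langle\psi,\operatorname{Tr}_\Theta(S)\psi'\rangle .$$

*Proof.* It suffices to treat a component $S:\tau a\to\tau a'$. Bend the line $a'$ and decompose $a\bar a'$ into irreducibles. This writes $S$ as a finite sum of terms $t^*\tau(s)$, where $s:a\to ca'$, $t:\tau\to\tau c$ and $c\in I$. A term with $c=1$ occurs only if $a=a'$. In that term $s=1$ and $t^*$ is the normalized partial trace of $S$.

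Each term satisfies
$$\langle\tau(L_{x,a'})\psi,\,t^*\tau(s)\,\tau(L_{x,a})\psi'\rangle=\langle t\psi,\tau(N)\psi'\rangle,\qquad N=c(L_{x,a'}^*)\,s\,L_{x,a}\in\mathcal L(c,\Lambda).$$
If $c=1$, then $N\Omega\approx\Omega$ and hence $\tau(N)\psi'\approx\psi'$. These terms give the right-hand side of the claim.

Let $c\ne1$, and choose a tail $\Lambda\Subset\Lambda'\Subset\Lambda''$. The vector $N\Omega\in\mathcal H_c$ is locally vacuum off $\Lambda$. Let $P$ be the contraction that Lemma 4.1 provides for it, supported in $\Lambda'$. Let $\Pi_1$ be the vacuum projection of Proposition 4.3 on an annulus in $\Lambda'$ around $U$.

The contraction $Z=\Pi_1P$ satisfies $Z\Omega\approx\Omega$, hence $Z^*\Omega\approx\Omega$, and also $c(Z)N\Omega\approx0$. The vectors $t\psi$ and $\psi'$ are vacuum on a tail $\Supset\Lambda'$. Therefore
$$\langle t\psi,\tau(N)\psi'\rangle\approx\langle\tau c(Z^*)\,t\psi,\tau(N)\psi'\rangle=\langle t\psi,\tau(c(Z)N)\psi'\rangle\approx0.\qquad∎$$

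### 5.2 The fusion code

Give $\operatorname{Hom}(\Theta^n,c)$ the inner product $\operatorname{Tr}(T^*T')$. Put $\mathcal V_n=\operatorname{Hom}(\Theta^n,1)$ and
$$J_{\mathfrak t}:\mathcal V_n\to\mathcal H,\qquad T\mapsto T\xi_{\mathfrak t}.$$
We call the range of $J_{\mathfrak t}$ the *code*.

Let $\mathfrak M_k=\bigoplus_cB(\operatorname{Hom}(\Theta^k,c))$. Its elements are the precompositions with elements $g\in\operatorname{End}(\Theta^k)$. For $n\ge k$, it has a \*-representation on $\mathcal V_n$ given by $T\mapsto T(g\times1)$.

**Proposition 5.4.** *Let $D$ be a bounded disc that contains $x_1,\dots,x_k$ in its interior and is separated from $\Lambda_{k+1},\dots,\Lambda_n$. Write $J=J_{\mathfrak t}$.*

1. *We have $J^*J\approx1$.*
2. *For every contraction $G\in\mathcal A_D\otimes B(\mathcal K)$, there is a contraction $\hat G\in\mathfrak M_k\otimes B(\mathcal K)$ with $J^*GJ\approx\hat G$.*
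3. *For every unitary $g\in\mathfrak M_k\otimes B(\mathcal K)$, there is a unitary $\check g$ with $\check gJ\approx Jg$. It acts on $D$, on $\mathcal K$, and on a further ancilla that starts and ends in a fixed state.*

*The operators $\hat G$ and $\check g$ do not depend on $n$ or on the last $n-k$ tails.*

*Proof.* Iterating Lemma 5.3 gives
$$\langle T\xi_{\mathfrak t},T'\xi_{\mathfrak t}\rangle\approx\operatorname{Tr}(T^*T')\qquad\text{for }T,T'\in\operatorname{Hom}(\Theta^n,c).\tag{5.1}$$
This proves (1).

Let $\mathfrak s$ consist of the first $k$ tails. Then $\xi_{\mathfrak t}=Y\xi_{\mathfrak s}$ for a bounded operator $Y$. For $A\in\mathcal A_D$ and $g\in\operatorname{End}(\Theta^k)$, it satisfies
$$Y\Theta^k(A)=\Theta^n(A)Y,\qquad Yg=(g\times1)Y.\tag{5.2}$$

For (2), define $\hat G$ by $\langle T,\hat GT'\rangle=\langle T\xi_{\mathfrak s},c(G)T'\xi_{\mathfrak s}\rangle\in B(\mathcal K)$, where $T,T'\in\operatorname{Hom}(\Theta^k,c)$. By (5.1), it is a contraction after a negligible rescaling. Write $\hat G=\sum_\mu g_\mu\otimes K_\mu$, using a fixed basis $(g_\mu)$ of $\operatorname{End}(\Theta^k)$. For $T,T'\in\mathcal V_n$, let $h$ be the partial trace of $T^*T'$ over the last $n-k$ factors. By (5.2) and Lemma 5.3,
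$$\langle JT,GJT'\rangle\approx\langle\xi_{\mathfrak s},h\,\Theta^k(G)\xi_{\mathfrak s}\rangle\approx\sum_\mu\operatorname{Tr}(hg_\mu)K_\mu=\langle T,\hat GT'\rangle .$$
The number of terms is fixed, so these estimates hold in operator norm, uniformly in $\mathcal K$.

For (3), choose orthonormal bases $(T_{c,j})_j$ of the spaces $\operatorname{Hom}(\Theta^k,c)$, and a disc $D'\Subset D$ with $x_1,\dots,x_k$ in its interior. Take their direct sum as the further ancilla, with a fixed unit vector $|0\rangle$. By (5.1), Lemma 4.2 and polarization, the two lists
$$(T_{c,j}\xi_{\mathfrak s}\otimes|0\rangle)_j\qquad\text{and}\qquad(\xi_{x_1,c}\otimes|c,j\rangle)_j$$
have negligibly different matrix elements outside $D'$. By (U), a unitary $u_c$ on $D'$ and the ancilla maps the first list to the second, up to negligible errors.

Put $u=\sum_cu_c\Pi_c$, with $(\Pi_c)$ supported in $D\setminus D'$. Let $g$ act on the ancilla and on $\mathcal K$, and set $\check g=u^*gu$. This unitary acts as $g$ on the vectors $T_{c,j}\xi_{\mathfrak s}$. Since $\xi_{\mathfrak s}$ is a fixed linear combination of the vectors $T_{c,j}^*T_{c,j}\xi_{\mathfrak s}$, equation (5.2) gives the claim for all $n$. ∎

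Taking linear combinations and compressing the ancilla in the last step gives the following. For each $g\in\operatorname{End}(\Theta^k)$, there is a bounded family $Z\in\mathcal A_D$ with
$$\Theta^k(Z)\xi_{\mathfrak s}\approx g\,\xi_{\mathfrak s}.\tag{5.3}$$

Now surround each $x_i$ by squares $D_0\Subset D_1\Subset D_2\Subset\Lambda_i$, as in Proposition 4.4.

**Proposition 5.5 (Completeness).** *Let $\psi\in\mathcal H_\tau\otimes\mathcal K$ be localized in the union of the squares $D_0$, with $\tau\in\mathsf{SSS}_f(\omega)$. Then*
$$Q_{x_1}\cdots Q_{x_n}\psi\approx\sum_jT_j\xi_{\mathfrak t}\otimes k_j,$$
*where $(T_j)$ is a basis of $\operatorname{Hom}(\Theta^n,\tau)$ and the $k_j$ are bounded ancilla vectors.*

*Proof.* We use induction on $n$, for all $\tau$ at once. If $n=0$, then $\psi$ is vacuum on the whole plane by Corollary 3.3. The claim follows because $\omega$ is pure.

Let $x=x_n$, and let $\psi_a$ be a component of $Q_x\psi$. Write $\xi=\xi_{x,a}$ and $L=L_{x,a}$. Choose tails $\Lambda_n\Subset\Delta\Subset\Delta'\Subset\Delta''$ separated from $\Lambda_1,\dots,\Lambda_{n-1}$. By Proposition 4.4 and Lemma 3.2,
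$$\psi_a\approx\|\psi_a\|^2\omega_{x,a}\quad\text{on }\Delta''.\tag{5.4}$$

Choose a second point $y$ with a tail in $\Delta$ separated from $\Lambda_n$. Apply (5.3) to the two points $x,y$ and to $g=(v_a\times v_{\bar a})\bar r_a(v_1^*\times v_1^*)$. After rescaling, this gives a bounded $Z\in\mathcal A_\Delta$ such that $M=\bar a(Z)L_{y,\bar a}\in\mathcal L(\bar a,\Delta)$ satisfies
$$a(M)\xi\approx\bar r_a\Omega .$$
The vector $\bar r_a\Omega\in\mathcal H_{a\bar a}$ induces the state $\omega$. By (5.4) and Lemma 5.1, the vector $\psi'=\tau(M)\psi_a$ is therefore vacuum on $\Delta'$ and dominated by $\psi_a$ off $\Delta$. So it is localized in the first $n-1$ squares.

The operator $N=d_a\,r_a^*\,\bar a(L)M$ commutes with $\mathcal A_{\Delta^c}$, so it lies in $\mathcal R_{\Delta'}$. Moreover,
$$a(N)\xi\approx d_a\,a(r_a^*)\,a\bar a(L)\,\bar r_a\Omega=d_a\,a(r_a^*)\bar r_a\,L\Omega\approx\xi .$$
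By (5.4), it follows that
$$\psi_a\approx\tau(N)\psi_a=d_a\,\tau(r_a^*)\,\tau\bar a(L)\,\psi' .$$
The remaining isometries $Q_{x_i}$ commute past $\tau(r_a^*)\,\tau\bar a(L)$. The induction hypothesis for $\psi'$, in the sector $\tau\bar a$, finishes the proof. ∎

## 6 Approximate conversion

The *range* of a circuit is the largest distance by which it can spread the support of an observable.

**Proposition 6.1.** *Let $\omega_1,\omega_2$ be admissible, and let $\mathsf F:\mathsf{SSS}_f(\omega_1)\to\mathsf{SSS}_f(\omega_2)$ be an embedding. For every $\ell$ there is a finite-depth circuit of range $O(\ell)$, acting on $\omega_2$ stacked with a product state, with the following property. Its output contains a copy of the spin system of $\omega_1$, on which it is negligibly close to $\omega_1$ on every square $B_s$ with $s$ fixed, uniformly in the origin.*

*Proof.* We use the faces $p$, edges $e$ and vertices $v$ of the square lattice of spacing $\ell$. Around each vertex, fix small squares $D_0\Subset D_1\Subset D_2$.

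*Step 1: a circuit that copies $\omega_1$ out of the system.* Give each face a register $p'$, isomorphic to its spins. Using a second register, prepare $p'$ in the restriction of $\omega_1$ to $p$. Let $\mathrm{Swap}_p$ exchange $p$ and $p'$.

Shrink the faces slightly. For each edge $e$, let $C_e$ be a thin rectangle along $e$ that joins the two shrunken faces and ends inside the squares $D_0$, short of the vertices. Dilate the channel of Lemma 3.4 for $C_e$ to a unitary $V_e$ with an ancilla. We choose the supports of the $V_e$ disjoint.

The circuit first applies all the $V_e$, and then all the gates
$$G_p=\Big(\prod_{e\subset\partial p}V_e\Big)\,\mathrm{Swap}_p\,\Big(\prod_{e\subset\partial p}V_e\Big)^*.$$
Arrange these gates in finitely many layers, so that gates in one layer share no vertex. Call a finite set of gates *closed* if, with each of its gates, it contains all earlier gates that share a vertex with it.

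A closed set, with edge set $\mathsf E$ and face set $\mathsf P$, produces the vector
$$\prod_{e\in\mathsf E}V_e\prod_{p\in\mathsf P}\mathrm{Swap}_p\,(\Omega_1\otimes\text{ancillas}).\tag{6.1}$$
After the swaps, the system is locally vacuum off the edges in $\mathsf E$. By Lemma 3.4, the vector (6.1) is therefore localized in the squares $D_0$ at the endpoints of these edges. The registers $p'$, $p\in\mathsf P$, jointly carry exactly the restriction of $\omega_1$ to these faces.

*Step 2: staying in the code.* Modify each gate as follows. Beforehand, at each of its two or four vertices $v$, undo the operator $Q_v$ applied by the previous gate at $v$, if there is one. Afterwards, apply $Q_v$ again, as a unitary with a fresh ancilla.

A closed set of modified gates produces (6.1), followed by one $Q_v$ at each vertex involved. This does not affect the registers $p'$. By Proposition 5.5, the vector is negligibly close to the code for these vertices, tensored with the ancillas. The same holds for any larger set of vertices, since $L_{v,1}=1$.

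*Step 3: transfer to $\omega_2$.* Each modified gate $G$ acts on some ancillas and on a disc $D_G$ that contains its own vertices and no others. Fix a large constant $s_0$. For each gate, choose a tail system for all vertices within distance $s_0$. Let it begin with the vertices of $G$, and let the other tails be separated from $D_G$.

Let $\hat G$ be the contraction from Proposition 5.4(2). Using one fresh qubit, dilate it to a unitary $g$ in $\mathfrak M_k$ tensored with the algebra of the ancillas.

The functor $\mathsf F$ identifies the spaces $\mathcal V_n$ of $\omega_1$ with subspaces of those of $\omega_2$, and each $\mathfrak M_k$ with a corner of the corresponding algebra. These identifications respect inner products, the actions of $\mathfrak M_k$, and braids. Extend $g$ by the identity, and let $\check g$ be the unitary that Proposition 5.4(3) provides for $\omega_2$. The new circuit prepares the same ancillas as before and applies $\check g$ in place of each $G$.

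To compare the two circuits, fix a $2\times2$ block of faces. Let $G_1,\dots,G_m$ be the smallest closed set containing their gates $G_p$, listed in order. In both circuits it determines the state of the registers $p'$ of the block. Its size is bounded, and we take $s_0$ larger than its diameter. Let $J^{(1)}$ and $J^{(2)}$ be the code maps of the two states for its vertices.

We claim that after $t$ gates the two circuits produce, up to negligible errors, $J^{(1)}\kappa_t$ and $J^{(2)}\kappa_t$ for the same vector $\kappa_t$. For $t=0$, take $v_1^*\times\dots\times v_1^*$ tensored with the initial ancilla vector. By Lemma 5.2, the claim is unaffected when we pass to the tail system of the next gate.

By Step 2, $G_tJ^{(1)}\kappa_{t-1}$ is negligibly close to the code. Hence
$$G_tJ^{(1)}\kappa_{t-1}\approx J^{(1)}\hat G_t\kappa_{t-1}.$$
In particular, $\|\hat G_t\kappa_{t-1}\|\approx1$. So the dilation $g_t$ acts on $\kappa_{t-1}$ as $\hat G_t$ does, up to a negligible error, and leaves its extra qubit in the initial state. Proposition 5.4(3) now gives $\check g_tJ^{(2)}\kappa_{t-1}\approx J^{(2)}\hat G_t\kappa_{t-1}$, which proves the claim.

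Both code maps are isometric up to negligible errors. The two circuits therefore leave negligibly different states on the registers $p'$ of the block, and for the first circuit that state is $\omega_1$. Corollary 3.3 extends the conclusion to every $B_s$. ∎

## 7 From approximate to exact conversion

We now remove the error in Proposition 6.1. The tool is a non-unitary circuit that fixes the vacuum and forces every vector to be vacuum.

### 7.1 A filter for the vacuum

**Lemma 7.1.** *Let $\omega$ be admissible. At each scale $\ell$ there are uniformly bounded operators $P_i$, arranged in three layers indexed by the faces, edges and vertices of the square lattice, with the following properties.*

1. *Each $P_i$ is supported near its cell, and the supports within one layer are at distance at least some fixed $\delta_0>0$ from each other.*
2. *We have $P_i\Omega\approx\Omega$.*
3. *For fixed $s$ and any bounded family $\psi$ in any representation, applying in order all the $P_i$ that meet $B_{s+3}$ produces a vector that is vacuum on $B_s$.*

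*Proof.* Fix small constants $\delta'\ll\delta\ll1$.

*Faces.* Let $C$ be a slightly shrunken face and $D$ a thin neighbourhood of $\partial C$ that covers $W\setminus C$. The repair map prepares the vacuum on $C\setminus U$, whatever its input. Dilate it to $V$ and put $P_p=V'^*V$, as in Lemma 4.1. Then $P_p\Omega\approx\Omega$, and the output of $P_p$ is locally vacuum on the face shrunk by $\delta'$.

*Edges.* Let $x_0,x_1$ be the points of $e$ at distance $\delta$ from its ends. Let $V_e$ dilate the channel of Lemma 3.4 for a thin rectangle along $[x_0,x_1]$ that joins the two shrunken faces. Then $V_e\Omega$ is localized in two squares of size $\ll\delta$ about $x_0$ and $x_1$. By Proposition 5.5,
$$Q_{x_0}Q_{x_1}V_e\Omega\approx\sum_aJ(T_a)\otimes k_a,$$
where $T_a$ is a unit vector spanning $\operatorname{Hom}(a\bar a,1)\subset\mathcal V_2$. Choose $a$ with $\|k_a\|^2\ge1/(2|I|)$. It remains to remove this pair of anyons.

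Let $y_0,y_1\in[x_0,x_1]$ lie at distance $\delta/10$ from $x_0,x_1$. Give the points $x_0,y_0,y_1,x_1$ tails that leave $e$ on the same side, in this order. By (5.3), there are three bounded operators that act on the code as follows:

- $Z$, supported in a thin neighbourhood of $[y_0,y_1]$, creates a pair $\bar a,a$ at $y_0,y_1$;
- $Z_0$, supported within $\delta/5$ of $x_0$, annihilates the pair $a,\bar a$ at $x_0,y_0$;
- $Z_1$, supported within $\delta/5$ of $x_1$, annihilates the pair $a,\bar a$ at $y_1,x_1$.

Here each pair of tails is moved to the front of the list by a braiding of the whole block. By naturality, the three operators act as the usual planar cups and caps.

On $J(T_a)$, their composite closes a single planar loop of type $a$, which has a fixed non-zero value. It annihilates the terms with other labels. Hence
$$P_e=\lambda\,Z_0Z_1Z\,\langle k_a|\,Q_{x_0}Q_{x_1}V_e$$
satisfies $P_e\Omega\approx\Omega$ for a bounded scalar $\lambda$.

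Now let the input be any vector that is locally vacuum on the shrunken faces. After $V_e$, it is vacuum on a neighbourhood of the support of $Z$. On that neighbourhood the output of $Z$ therefore agrees with a multiple of $Z\Omega$, which is localized in $\{y_0,y_1\}$. All the other factors act within $\delta/5$ of $x_0$ or $x_1$. So after the second layer the vector is locally vacuum off the squares of radius $2\delta$ about the vertices.

*Vertices.* Take $Q_v$ from Proposition 4.4, with $D_0$ the square of radius $2\delta$. By Proposition 5.5, $Q_v\Omega\approx\Omega\otimes k$ for a unit ancilla vector $k$ with label $|1\rangle$. Put $P_v=\langle k|Q_v$. By Proposition 4.4, its output is locally vacuum on the interior of $D_2$. Corollary 3.3 now gives (3). ∎

### 7.2 The iteration

**Proposition 7.2.** *Under the hypotheses of Proposition 6.1, $\omega_2\sim\omega_1\otimes\phi$ for some pure state $\phi$.*

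*Proof.* Let $\varphi_0$ be the output of Proposition 6.1 at a large scale $\ell$. Put $\ell_n=M^{n+1}\ell$, where $M$ is a large constant. We construct pure states $\varphi_n$, each obtained from $\omega_2$ and a product state by a circuit of range at most $\delta_0\ell_n/4$.

Let $P_i$ be the operators of Lemma 7.1 for $\omega_1$ at scale $\ell_n$, acting on the copy of its spin system. Let $\Psi$ be the GNS vector of $\varphi_n$, and put
$$\epsilon_n=\sup_i\|(P_i-1)\Psi\|.$$
Then $\epsilon_0$ is negligible in $\ell$. In step $n$ we measure lengths in units of $\ell_n$, and "negligible" refers to $\ell_n$. By Lemma 3.1(1) for $\omega_2$, the state $\varphi_n$ factorizes up to a negligible error between a bounded region and the complement of its $\delta_0$-neighbourhood.

*Linearizing the filter.* Let $\mathcal S$ be a set of boundedly many gates, ordered by layers, and let $P_{\mathcal S}$ be their product. Then
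$$P_{\mathcal S}\Psi=\Psi+\sum_{i\in\mathcal S}P_{>i}(P_i-1)\Psi,$$
where $P_{>i}$ is the product of the later gates.

The *forward cone* of $i$ consists of the gates that can be reached from $i$ by a chain in $\mathcal S$ of increasing layers, with successive supports at distance less than $\delta_0$. Write $P_{>i}=P_i^+P_i^0$, where $P_i^+$ is the product over the forward cone. The remaining factor $P_i^0$ is supported at distance at least $\delta_0$ from $P_i$, and $\|(P_i^0-1)\Psi\|=O(\epsilon_n)$. By factorization, $\|(P_i-1)(P_i^0-1)\Psi\|$ is $O(\epsilon_n^2)$ plus a negligible term.

Let $\chi_i$ be the component of $P_i^+(P_i-1)\Psi$ orthogonal to $\Psi$. Then, up to negligible terms,
$$P_{\mathcal S}\Psi=(1+z)\Psi+\sum_{i\in\mathcal S}\chi_i+O(\epsilon_n^2),\qquad|z|,\ \|\chi_i\|=O(\epsilon_n).\tag{7.1}$$

*Replacing it by a unitary.* There is an anti-Hermitian operator $K_i$, supported within distance $4$ of $P_i$, with
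$$K_i\Psi\approx\chi_i,\qquad\|K_i\|\le\|\chi_i\|.$$
If $\|\chi_i\|^4$ is smaller than the factorization error, take $K_i=0$. Otherwise put $\eta=\chi_i/\|\chi_i\|$. Since $\chi_i$ is created from $\Psi$ by a local operator, the lists $(\Psi,\eta)$ and $(\eta,-\Psi)$ have negligibly different matrix elements outside the stated support. By (U), a local unitary $u$ maps the first list to the second, up to negligible errors. Take $K_i=\|\chi_i\|(u-u^*)/2$.

Define $K_i$ in this way for every $i$, using the full forward cones. Arrange the gates $e^{K_i}$ in a fixed number of layers, and let $\varphi_{n+1}$ be the result of applying this circuit to $\varphi_n$. Its range is $O(\ell_n)$, with a constant independent of $M$. The required bound on the total range therefore persists if $M$ is large.

*The new error.* Let $\mathcal S$ consist of all gates that meet a square larger than $B_{2M}$ by a sufficiently large constant. For gates near its boundary, use the $K_i$ defined by the forward cones within $\mathcal S$. These do not affect $B_{2M}$, so the vector $\Psi'=\prod_{i\in\mathcal S}e^{K_i}\Psi$ induces $\varphi_{n+1}$ there. By (7.1), up to negligible terms,
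$$\Psi'=\Psi+\sum_i\chi_i+O(\epsilon_n^2)=(1-z)P_{\mathcal S}\Psi+O(\epsilon_n^2).\tag{7.2}$$
By Lemma 7.1(3), $P_{\mathcal S}\Psi$ is vacuum for $\omega_1$ on $B_{2M}$. For a suitable origin, this square contains the support of any given gate of the next filter. By Lemma 7.1(2) at the next scale, we obtain
$$\epsilon_{n+1}\le C\epsilon_n^2+g(\ell_n).$$
Here $C$ and the rapidly decaying function $g$ do not depend on $n$ or $\ell$.

Choose $\ell$ so large that $\epsilon_0$ and all $g(\ell_n)$ are at most $1/(4C)$. Then $\epsilon_n\le1/(2C)$ for all $n$, and $\epsilon_n\to0$. For each $p$, eventually $C\epsilon_n\le M^{-p}/2$. Hence $\epsilon_n=O(\ell_n^{-p})$ for all $p$.

*The limit.* Run the $n$-th circuit during a time interval of length $2^{-n-1}$. The generating interaction has terms of diameter $O(\ell_n)$ and norm $O(2^n\epsilon_n)$, and each site meets boundedly many of them at any time. The infinite composition is therefore an LGA.

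By (7.2), the limit state restricts to exactly $\omega_1$ on the copy of its spin system. Since this restriction and the limit state are both pure, the limit state equals $\omega_1\otimes\phi$ with $\phi$ pure. ∎

## 8 Proof of Theorem 1.1

Write $N(\omega)$ for the number of irreducible sectors of $\omega$.

*Proof of Theorem 1.1.* The "if" direction of (1) is Proposition 7.2. The "only if" direction follows from Lemma A.1.

For (2), suppose that the two categories are equivalent. By (1), $\omega_2\sim\omega_1\otimes\phi$. By Lemma A.1, $\phi$ is admissible and
$$N(\omega_1)N(\phi)\le N(\omega_2)=N(\omega_1).$$
So $\mathsf{SSS}_f(\phi)$ is trivial, and it embeds in the sector category of a product state. Applying (1) again shows that $\phi\otimes\phi'$ is equivalent to a product state for some $\phi'$. Thus $\phi$ is invertible.

Conversely, let $\omega_2\sim\omega_1\otimes\iota$, and let $\iota'$ be an inverse of $\iota$. Then
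$$N(\omega_1)\le N(\omega_1\otimes\iota)\le N(\omega_1\otimes\iota\otimes\iota')=N(\omega_1).$$
The embedding of $\mathsf{SSS}_f(\omega_1)$ in $\mathsf{SSS}_f(\omega_2)$ is therefore an equivalence. ∎

*Proof of Corollary 1.2.* By Lemmas A.1 and A.2, tensor factors of Levin–Wen phases are admissible. Conversely, let $\omega$ be admissible and put $\mathcal C=\mathsf{SSS}_f(\omega)$. The braiding embeds $\mathcal C$ in $Z(\mathcal C)$, which by [4, Theorem 1.1] is the sector category of the Levin–Wen state of $\mathcal C$. Now apply Theorem 1.1(1). The second statement follows in the same way from Theorem 1.1(2). ∎

## Appendix A. Permanence properties and Levin–Wen states

We use the following standard consequence of Lieb–Robinson bounds (see [3, 17, 20]). Let $\alpha$ be an LGA. There is a rapidly decaying function $g$ such that, whenever $\varepsilon_g(X,Y)<\infty$, there is a unitary $u\in\mathcal A$ with
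$$\alpha(\mathcal A_X)\subset u\mathcal A_Yu^*,\qquad\alpha(\mathcal A_{Y^c})\subset u\mathcal A_{X^c}u^*,\qquad\|u-1\|\le\varepsilon_g(X,Y).\tag{A.1}$$
One obtains $u$ by deleting the interaction terms that cross a curve midway between $X$ and $Y^c$, and approximating the resulting correction by a unitary supported in $Y\setminus X$. The same statement holds for $\alpha^{-1}$.

**Lemma A.1.**

1. *Assumptions H and M hold for $\omega\otimes\omega'$ if and only if they hold for both factors. They are preserved by LGAs.*
2. *For states satisfying these assumptions, $\mathsf{SSS}_f(\omega)$ embeds in $\mathsf{SSS}_f(\omega\otimes\omega')$, and $N(\omega\otimes\omega')\ge N(\omega)N(\omega')$. If $\omega'$ is a product state, the embedding is an equivalence.*
3. *Such states in the same phase have equivalent categories $\mathsf{SSS}_f$.*
4. *Admissibility passes to equivalent states and to tensor factors.*

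*Proof.* (1) For Assumption H and stacking, use the commutation theorem for tensor products. Repair maps can be tensored. Conversely, a repair map $\mathcal E$ for $\omega\otimes\omega'$ gives the repair map $A\mapsto(\mathrm{id}\otimes\omega')\mathcal E(A\otimes1)$ for $\omega$.

Now let $\alpha$ be an LGA. Realize $\omega\circ\alpha$ on $\mathcal H$, with cone algebras $\tilde{\mathcal R}_\Lambda=\alpha(\mathcal A_\Lambda)''$. By (A.1) and Assumption H for $\omega$, we have $\tilde{\mathcal R}_{\Lambda^c}'\subset u\tilde{\mathcal R}_{\Lambda'}u^*$ for some $u\in\mathcal A$. Then (∗) gives Assumption H for $\omega\circ\alpha$.

For Assumption M, let $C_j$ be the union of the balls about $x\in C$ of radius $j\,d(x,W^c)/5$. Define $D_j$ in the same way from $D$ and $U$, and note that it is connected or empty. Let $\mathcal E$ be the repair map of $\omega$ for $C_1\subset C_2$ and $D_1\subset D_2$. By (A.1), the map $\alpha^{-1}\mathcal E\alpha$ has the following properties, up to errors of the form allowed in Assumption M:

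- it is supported in $W$;
- it preserves $\omega\circ\alpha$ on $\mathcal A_{U^c}$;
- its values on $\mathcal A_{U^c}$ commute with $\mathcal A_{C\cup D}$.

Replace it by the nearby map supported in $W$, and compose with the erasure of $(C\cup D)\cap W$. This gives the required repair map.

(2) The functor is $\rho\mapsto\rho\otimes\mathrm{id}$. Tensor products of irreducible anyon representations of the two factors are irreducible anyon representations, and distinct pairs give inequivalent ones.

Suppose $\omega'$ is a product state. An anyon representation of the stack is normal on the second factor in each of two complementary half-planes, where that factor generates type I algebras. So it restricts to a multiple of the vacuum representation of $\omega'$. It is therefore of the form $\rho\otimes\mathrm{id}$ (compare [20]).

(3) This is the stability argument of [3]. By (A.1), $\omega$ and $\omega\circ\alpha$ have the same algebra $\mathcal B$. Suppose $\rho$ is localized in $\Lambda$ for $\omega$, and $\alpha(\mathcal A_{\Lambda'^c})\subset u\mathcal A_{\Lambda^c}u^*$. Then $\operatorname{Ad}(u\rho(u^*))\circ\rho$ is localized in $\Lambda'$ for $\omega\circ\alpha$. The two categories are thus full subcategories of $\operatorname{End}(\mathcal B)$, with the same objects up to inner automorphisms. The braidings can be computed with transporters to cones receding to infinity, for which $u\to1$. So they agree.

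(4) By Proposition 4.3, the category of an admissible state is a fusion category. A full tensor subcategory of a fusion category that is closed under subobjects is rigid [21, §4.11]. Now use (1)–(3). ∎

**Lemma A.2.** *Levin–Wen ground states are admissible.*

*Proof.* Haag duality for these models is proved in [22, 23]; see also [10]. Assumption C then follows from [4].

For Assumption M, tile the plane by a sufficiently coarse brick wall. By [24], a finite union $X$ of bricks has entropy
$$S(X)=\alpha|\partial X|-\gamma\,b_0(\partial X),$$
where $\alpha,\gamma$ are constants and $b_0$ counts connected components.

Let $C$ be a single brick, and let $D$ be a finite connected union of bricks adjacent to $C$, or empty. Let $B$ consist of the neighbours of $C$ that are not in $D$, and let $A$ be the rest of the plane. By purity,
$$I(A:C\mid B)=S(CD)-S(D)+S(CB)-S(B).$$
The length terms cancel. Suppose $B$ and $D$ each meet $C$ in $k\ge1$ arcs. Since $D$ is connected,
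$$b_0(\partial(CD))-b_0(\partial D)=k-1,\qquad b_0(\partial(CB))-b_0(\partial B)=1-k .$$
Hence $I(A:C\mid B)=0$. The same count gives zero when $B$ or $D$ is empty. By Petz's theorem [25], a channel on $BC$ then recovers the state on $ABC$ from its restriction to $AB$.

For general $C$ and $D$, consider the bricks that meet $C\cup D$. In each connected component, repair those that do not meet $D$ one at a time, keeping the unrepaired part of the component connected. The composite channel acts within a bounded distance of $C$, and it restores the state exactly beyond a bounded distance from $D$. Assumption M therefore holds with a compactly supported $f$. ∎

## References

1. A. Kitaev, *Anyons in an exactly solved model and beyond*, Ann. Phys. 321 (2006).
2. P. Naaijkens, *Localized endomorphisms in Kitaev's toric code on the plane*, Rev. Math. Phys. 23 (2011).
3. Y. Ogata, *A derivation of braided C\*-tensor categories from gapped ground states satisfying the approximate Haag duality*, J. Math. Phys. 63 (2022).
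4. A. Bols, B. Kjær, *Sector theory of Levin-Wen models II: Fusion and braiding*, arXiv:2603.01936.
5. J. Haah, *Classification of translation invariant topological Pauli stabilizer codes for prime dimensional qudits on two-dimensional lattices*, J. Math. Phys. 62 (2021).
6. L. Lootens, B. Vancraeynest-De Cuiper, N. Schuch, F. Verstraete, *Mapping between Morita-equivalent string-net states with a constant depth quantum circuit*, Phys. Rev. B 105 (2022).
7. I. H. Kim, D. Ranard, *Classifying 2D topological phases: mapping ground states to string-nets*, arXiv:2405.17379.
8. B. Shi, K. Kato, I. H. Kim, *Fusion rules from entanglement*, Ann. Phys. 418 (2020).
9. *Why 2D topological phases are classified by anyons, up to invertible states*, arXiv:2612.49215.
10. K. Kato, Y. Ogata, *From entanglement bootstrap to DHR theory*, arXiv:2610.38821.
11. X. Li, T.-C. Lin, J. McGreevy, B. Shi, *Strict area law entanglement versus chirality*, Phys. Rev. Lett. 134 (2025).
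12. D. Wallick, H. Wilming, *A nonabelian anyon violates Haag duality*, arXiv:2609.01267.
13. F. G. S. L. Brandão, M. J. Kastoryano, *Finite correlation length implies efficient preparation of quantum thermal states*, Commun. Math. Phys. 365 (2019).
14. B. Gui, *Categorical extensions of conformal nets*, Commun. Math. Phys. 383 (2021).
15. Y. Kawahigashi, R. Longo, M. Müger, *Multi-interval subfactors and modularity of representations in conformal field theory*, Commun. Math. Phys. 219 (2001).
16. S. Bravyi, M. B. Hastings, S. Michalakis, *Topological quantum order: stability under local perturbations*, J. Math. Phys. 51 (2010).
17. B. Nachtergaele, R. Sims, A. Young, *Quasi-locality bounds for quantum lattice systems I*, J. Math. Phys. 60 (2019).
18. A. Uhlmann, *The "transition probability" in the state space of a \*-algebra*, Rep. Math. Phys. 9 (1976).
19. O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 1*, 2nd ed., Springer, 1987.
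20. P. Naaijkens, Y. Ogata, *The split and approximate split property in 2D systems: stability and absence of superselection sectors*, Commun. Math. Phys. 392 (2022).
21. P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, *Tensor Categories*, AMS, 2015.
22. Y. Ogata, D. Pérez-García, A. Ruiz-de-Alarcón, *Haag duality for 2D quantum spin systems*, arXiv:2509.23734.
23. P. Naaijkens, D. Penneys, D. Wallick, *Local topological order, Haag duality, and reflection positivity*, arXiv:2605.10693.
24. M. Levin, X.-G. Wen, *Detecting topological order in a ground state wave function*, Phys. Rev. Lett. 96 (2006).
25. D. Petz, *Sufficient subalgebras and the relative entropy of states of a von Neumann algebra*, Commun. Math. Phys. 105 (1986).
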